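\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cind}{\textrm{c-}\mathrm{Ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\PP}{\mathfrak{p}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sI}{\mathsf{I}}
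\newcommand{\sN}{\mathsf{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the distinction of toral supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple $p$-adic group, with $p$ large. For a toral supercuspidal representation $\pi$ of any length and any algebraic subgroup $H$, we express the dimension of $\Hom_H(\pi,\chi)$ through symplectic volumes. If $H$ is spherical and the inducing character avoids finitely many walls, the answer is a count of rational orbits. This carries the toral case of Hakim--Murnaghan theory from symmetric spaces to all spherical varieties. We then construct a supercuspidal representation of $\mathrm{SU}_8$ that is distinguished by a symmetric subgroup, but whose geometric wavefront orbit does not meet $\fh^\perp$. This disproves the conjectural $p$-adic analogue of a theorem of Gourevitch and Sayag.
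\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive $p$-adic group, $H$ an algebraic subgroup and $\chi$ a character of $H$. An irreducible representation $\pi$ of $G$ is \emph{distinguished} by $(H,\chi)$ if the multiplicity
$$m(\pi)=\dim\Hom_H(\pi,\chi)$$
is nonzero. The main case is that of a \emph{spherical} subgroup, one for which a Borel subgroup has an open orbit on $X=G/H$ over the algebraic closure. Here Y.~Sakellaridis and A.~Venkatesh \cite{SV} conjecture that the spectrum of $L^2(X)$ is governed by a dual group attached to $X$. For the supercuspidal representations built by J.~Adler \cite{Ad} and J.K.~Yu \cite{Yu}, one can ask for more, namely the value of $m(\pi)$ in terms of the inducing data.

For symmetric subgroups this problem was solved by J.~Hakim and F.~Murnaghan \cite{HM}; see also \cite{Mu,Zh}. Their method is to adjust the datum until it is compatible with the involution, so it is not available for other subgroups. Beyond symmetric spaces, results have been obtained model by model. S.~DeBacker and M.~Reeder treat Whittaker models \cite{DR}. C.~Wan and L.~Zhang study a list of strongly tempered models by the local trace formula \cite{WZ}, and Y.~Ge has recently proved multiplicity one for five such models \cite{Ge}. Wan has conjectured a general formula in terms of germs of characters \cite{Wa}. We know of no earlier description in terms of inducing data that applies to a general spherical subgroup. Our first goal is to give one for \emph{toral} supercuspidal representations in the sense of \cite{LN}: those whose twisted Levi sequence, of any length, begins with an anisotropic maximal torus.

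Our second goal concerns a proposed obstruction to distinction. For real groups, D.~Gourevitch and E.~Sayag \cite{GS} proved that if $\pi$ is distinguished by a spherical subgroup $H$ (with $\chi=1$), then the open orbit in the annihilator variety of $\pi$ meets $\fh^\perp$. They conjectured a $p$-adic analogue. In that setting the annihilator variety is replaced by the \emph{geometric wavefront set}, which is the Zariski closure, over $\bar F$, of the nilpotent orbits in the local character expansion. C.-C.~Tsai has since shown that this set can be reducible \cite{Ts}, so we state the analogue in a form that his examples do not affect.
\begin{itemize}
\item[$(\ast)$] If $H$ is spherical, $\Hom_H(\pi,1)\neq0$, and the geometric wavefront set of $\pi$ is the closure of one orbit $\mathbf O$, then $\mathbf O$ meets $\fh^\perp$ over $\bar F$.
\end{itemize}

We use an identity from the work of P.~Latham and M.~Nevins on unicity of types \cite{LN}. They observe that a shallow twist of the character of the torus $T$ multiplies the inducing representation by a character. A Mackey component therefore detects the twist only on its stabilizer in $T$, and they find this stabilizer from the fixed points of $T$ in the building. We apply the twisting identity to restriction to $H$. We first treat all depth-zero twists together, and then separate them by means of fixed points of $T$ on a symplectic manifold.

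To state the results, take $G$ semisimple and $p$ large, as in Section~\ref{S:notation}. Let $\pi(T,\theta)$ be toral, and let $\xi\in\ft$ represent $\theta$ on $T_{0+}$. Write $T=T'\times T_{0+}$ with $T'$ finite. Let $M$ be the cotangent bundle of $X$, twisted by the differential $\eta$ of $\chi$. Let $\mu$ be its moment map, and put $\Sigma=\mu^{-1}(\xi+\ft_0)$. We write $(H_x,\chi_x)$ for the conjugate of $(H,\chi)$ attached to $x\in X$. The following combines Theorems~\ref{T:fixed} and~\ref{T:count} with Proposition~\ref{P:necessary}.

\begin{theorem*}
Let $H$ be any algebraic subgroup. The multiplicities of the depth-zero twists of $\pi(T,\theta)$ add up to the symplectic volume of $\Sigma$. If this volume is finite, as it is whenever $H$ is spherical, then for explicit signs $\ep(s,x)$ we have
$$
m(\pi(T,\theta))=\frac1{|T'|}\sum_{s\in T'}\theta(s)^{-1}\int_{\Sigma^s}\chi_x(s)\,\ep(s,x).
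$$
If $H$ is spherical and $\theta$ is $X$-regular (Definition~\ref{D:regular}), choose one fibre of $\mu$ in each branch of $\Sigma$. Then $m(\pi(T,\theta))$ is the number of $T$-orbits of points $(x,\zeta)$ in these fibres for which $\theta=\chi_x\ep_x$ on $T\cap H_x$. Here $\ep_x$ is an explicit quadratic character.
\end{theorem*}

The $T$-orbits in $\mu^{-1}(\xi)$ correspond to the $H$-orbits in $\Ad(G)\xi\cap(\eta+\fh^\perp)$. The theorem is thus an exact $p$-adic counterpart of the multiplicity formulas of V.~Guillemin and S.~Sternberg \cite{GuS}; compare also \cite{Ho,NV}. The regularity condition is automatic for symmetric spaces and for Whittaker models.

The same Mackey analysis computes generalized Whittaker models, and leads to our second result (Theorem~\ref{T:counter}).

\begin{theorem*}
Statement $(\ast)$ is false. It fails for a supercuspidal representation of the quasi-split group $\mathrm{SU}_8$ and the symmetric subgroup $\mathrm S(\mathrm U_5\times\mathrm U_3)$.
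\end{theorem*}

Section~\ref{S:notation} fixes notation and hypotheses, and Section~\ref{S:construction} presents the Adler--Yu construction in exponential coordinates. We match Mackey components with open subsets of $\Sigma$ in Section~\ref{S:Mackey} and compute their volumes in Section~\ref{S:fixed}. Spherical subgroups are treated in Section~\ref{S:spherical}, and consequences for $L$-packets are drawn in Section~\ref{S:packets}. The counterexample is in Section~\ref{S:counter}, which uses only Sections~\ref{S:notation}--\ref{S:Mackey}.

Some questions are left open. The exponential map confines us to large $p$. We do not treat data whose smallest twisted Levi subgroup is noncompact. Finally, we confirm the prediction of \cite{SV} on the image of a toral parameter when $X$ has full rank. For other $X$ we confirm it only on wild inertia and modulo the dual torus; the rest would require comparing $\ep_x$ with the tame characters in \cite{Ka}.

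\section{Notation}\label{S:notation}

Let $F$ be a finite extension of $\mathbb Q_p$, with ramification index $e$, integers $\mathcal O$, maximal ideal $\PP$ and residue field of order $q$. Let $C$ be the completion of $\bar F$, with uniformizers of $F$ having absolute value $q^{-1}$. Fix a character $\Lambda$ of $F$ of conductor $\PP$. Bold letters denote algebraic groups and varieties.

Let $\GG$ be a connected semisimple $F$-group, $G=\GG(F)$, and $\fg$ its Lie algebra. We identify $\fg$ with its dual by the Killing form $\langle\,,\rangle$. For a subspace or lattice $\mathfrak l\subseteq\fg$, put $\mathfrak l^\perp=\{\zeta\mid\Lambda\langle\zeta,\mathfrak l\rangle=1\}$.

Let $\GG^0$ be an anisotropic twisted Levi subgroup of $\GG$. Let $\TT\subseteq\GG^0$ be a maximal torus, split by a Galois extension $E/F$ of degree $N$. In Sections~\ref{S:fixed}--\ref{S:packets} we take $\GG^0=\TT$. With $h$ the largest Coxeter number of a simple factor of $\GG$, we assume
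\begin{equation}\label{E:p}
p>2h\qquad\text{and}\qquad p>4Ne+1.
\end{equation}
For the minimal splitting field, $N$ is bounded in terms of the rank. By \eqref{E:p}, $p$ divides neither $N$ nor the order of the Weyl group $W$. Set $\tau=q^{-1/2N}$, so that
\begin{equation}\label{E:tau}
|p|^{1/(p-1)}>\tau^{1/2}.
\end{equation}

The building of $G^0$ is a point, and all Moy--Prasad filtrations are taken at that point. They come from a norm $|\cdot|$ on $\fg\otimes C$, with $\fg_r=\{Y\in\fg\mid |Y|\leq q^{-r}\}$. This norm is self-dual, it satisfies $|[Y,Y']|\leq|Y||Y'|$, and $|Y|=\max_\alpha|Y_\alpha|$. Here $\alpha$ runs over the weights of $\TT$ on $\fg$, including $0$. We assume $\fg^0_{0+}=\fg^0_{1/N}$, which is automatic when $\GG^0=\TT$. Let $\fg^1$ be the orthogonal complement of $\fg^0$.

Let $\HH$ be an algebraic $F$-subgroup of $\GG$, and put $H=\HH(F)$ and $X=G/H$. Throughout, $\chi$ is a character of $H$ with a \emph{differential} $\eta$. This means that $\eta$ is an $\HH$-invariant linear form on $\fh$, and $\chi(\exp Y)=\Lambda(\eta(Y))$ for all $Y\in\fh$ such that the eigenvalues of $\ad_\fg Y$ have absolute value at most $\tau$. Examples are the trivial character and the characters $\Lambda\circ f$, for $f\colon\HH\to\mathbb G_a$ a homomorphism; the latter include those of the Whittaker, Bessel and Shalika models.

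For $x=gH\in X$, let $H_x,\fh_x,\chi_x,\eta_x$ be the conjugates by $g$, and define
$$
M_x=\{\zeta\in\fg\mid\langle\zeta,\cdot\rangle=\eta_x\text{ on }\fh_x\},\qquad
M=\{(x,\zeta)\mid\zeta\in M_x\}.
$$
The twisted cotangent bundle $M$ is symplectic, with moment map $\mu(x,\zeta)=\zeta$. Symplectic $F$-manifolds are given their Liouville measure, normalized to be self-dual with respect to $\Lambda$ on each tangent space.

Finally, let $\sV$ be a symplectic space over the residue field, and $w(s,\sV)$ the character of its Weil representation. We use two facts from \cite[Theorem 2.4 and Corollary 4.8.1]{Gr}.
\begin{itemize}
\item[(W1)] If $s$ is semisimple, then $w(s,\sV)=\pm|\sV^s|^{1/2}$.
\item[(W2)] If $\sI\subseteq\sV$ is isotropic, then its stabilizer acts on the $\sI$-fixed vectors by the Weil representation of $\sI^\perp/\sI$, twisted by $\sgn\det(\cdot\,|\,\sI)$. Here $\sgn$ is the quadratic character of the residue field.
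\end{itemize}

\section{The construction of the supercuspidal representations}\label{S:construction}

The material of this section goes back to \cite{Ho,Ad,Yu,KM}. We include proofs because we need Lemma~\ref{L:slice} in analytic families.

Let $\xi\in\ft$ have centralizer $\GG^0$, and suppose that $|\alpha(\xi)|>1$ for every root $\alpha$ outside $\GG^0$. For each weight $\alpha$ put $c_\alpha=\max(|\alpha(\xi)|^{1/2},\tau^{-1})$, and define mutually dual, $G^0$-invariant norms
$$
\|Y\|=\max_\alpha c_\alpha|Y_\alpha|,\qquad \|\zeta\|^*=\max_\alpha c_\alpha^{-1}|\zeta_\alpha|.
$$
Since $c_{\alpha+\beta}\leq\max(c_\alpha,c_\beta)\leq\tau c_\alpha c_\beta$, we have
\begin{equation}\label{E:norms}
\|[Y,Y']\|\leq\tau\|Y\|\|Y'\|,\quad
\|[Y,\zeta]\|^*\leq\tau\|Y\|\|\zeta\|^*,\quad
\|[Y,\xi]\|^*=\|Y^1\|,
\end{equation}
where $Y^1$ is the component of $Y$ in $\fg^1$. Set
$$
\fj=\{Y\in\fg\mid\|Y\|\leq1\},\qquad\fj_+=\{Y\in\fg\mid\|Y\|<1\},\qquad\fv=\fj\cap\fg^1.
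$$
Both $\fj$ and $\fj_+$ meet $\fg^0$ in $\fg^0_{0+}$. The lattice $\fj_+^\perp$ is the closed unit ball of $\|\cdot\|^*$ in $\fg$, and it meets $\fg^0$ in $\fg^0_0$. By \eqref{E:norms}, the form $\langle\xi,[Y,Y']\rangle$ modulo $\PP$ makes $\sV=\fj/\fj_+$ a symplectic space.

The coefficients of degree $k$ in the Campbell--Hausdorff series have absolute value at most $|p|^{-(k-1)/(p-1)}$. By \eqref{E:tau} and \eqref{E:norms}, for $Y,Y'\in\fj$ this gives
$$
\log(\exp Y\exp Y')=Y+Y'+\tfrac12[Y,Y']+Y'',\qquad Y''\in\fj_+,\quad\langle\xi,Y''\rangle\in\PP .
$$
Hence $J=\exp\fj$ and $J_+=\exp\fj_+$ are groups, and successive approximation gives $J=\exp(\fv)G^0_{0+}$. Moreover $\exp Y\mapsto(Y+\fj_+,\Lambda\langle\xi,Y\rangle)$ is a $G^0$-equivariant homomorphism from $J$ to the Heisenberg group of $\sV$. So $\psi(\exp Y)=\Lambda\langle\xi,Y\rangle$ is a character of $J_+$, and exactly one irreducible representation $\kappa_J$ of $J$ contains it. Put $K=G^0J$.

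\begin{lemma}\label{L:slice}
The group $J$ preserves $\xi+\fj_+^\perp$. For each $\zeta\in\xi+\fj_+^\perp$ there is a unique $Y(\zeta)\in\fv$ such that $\Ad(\exp(-Y(\zeta)))\zeta\in\xi+\fg^0_0$.

Furthermore, $Y(\zeta)$ is given by a power series that converges on the closed polydisc $\xi+\fj_+^\perp\otimes\mathcal O_C$. On this polydisc, $\zeta'=\Ad(\exp(-Y(\zeta)))\zeta$ lies in $\fg^0\otimes C$ and satisfies $|\zeta'-\xi|\leq1$.
\end{lemma}

\begin{proof}
For $\|Y\|\leq1$ and $\|\zeta-\xi\|^*\leq1$, write $\Ad(\exp(-Y))\zeta=\zeta-[Y,\xi]+R$, where
$$
R=-[Y,\zeta-\xi]+\sum_{k\geq2}\frac{(-\ad Y)^k\zeta}{k!}.
$$
We have $\|[Y,\zeta]\|^*\leq\|Y\|$. The numbers $\tau^{k-1}/|k!|$, for $k\geq2$, are at most $\tau$ and tend to $0$. So $\|R\|^*\leq\tau$, and $R$ is $\tau$-Lipschitz in $Y$. This proves the first assertion.

The vanishing of the $\fg^1$-component is the equation $[Y,\xi]=\zeta^1+R^1$. By the last identity in \eqref{E:norms}, this is a fixed point problem for a contraction of the unit ball of $\fg^1$. It has a unique solution, whether the coefficients lie in $F$ or in the Tate algebra of the polydisc. Finally, $\|R\|^*\leq\tau$ implies that the $\fg^0$-component of $R$ has norm $|\cdot|$ at most $1$.
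\end{proof}

\begin{proposition}\label{P:irred}
If $\kappa$ is an irreducible representation of $K$ containing $\psi$, then $\pi(\kappa)=\cind_K^G\kappa$ is irreducible and supercuspidal.
\end{proposition}

\begin{proof}
As $K$ normalizes $\psi$, it suffices to show that any $g$ intertwining $\psi$ lies in $K$. For such $g$, the set $\xi+\fj_+^\perp$ meets its image under $\Ad(g)$. By Lemma~\ref{L:slice} we may change $g$ within $JgJ$ so that it carries one element of $\xi+\fg^0_0$ to another.

The semisimple parts of these two elements are $\GG^0(C)$-conjugate to $\xi+a$ and $\xi+a'$, with $a,a'\in\ft\otimes C$ of norm at most $1$. Their centralizers lie in $\GG^0$. Some $v\in W$ takes $\xi+a$ to $\xi+a'$. The average of $\xi$ over the powers of $v$ is fixed by $v$ and lies within distance $1$ of $\xi$. Only roots of $\GG^0$ can vanish on it, so $v$ lies in the Weyl group of $\GG^0$. Hence $g\in G^0$.
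\end{proof}

Now let $\GG^0=\TT$. Then $T=T'\times T_{0+}$ with $T'$ finite of order prime to $p$, and $K=T'\ltimes J$. Let $\theta$ be a character of $T$ that agrees with $\psi$ on $T_{0+}$; it determines $\xi$ modulo $\ft_0$. Let $\kappa(\theta)$ be the extension of $\kappa_J$ in which $T'$ acts by $\theta$ times the Weil representation of $\sV$. The representations $\pi(T,\theta)=\pi(\kappa(\theta))$ are the toral supercuspidal representations. The twisted Levi sequence is recovered by sorting the roots according to $|\alpha(\xi)|$. For a character $\theta'$ of $T/T_{0+}=K/J$ we have, as in \cite[\S4]{LN},
\begin{equation}\label{E:twist}
\kappa(\theta\theta')=\kappa(\theta)\otimes\theta'.
\end{equation}

\section{Mackey decomposition and the moment map}\label{S:Mackey}

By Frobenius reciprocity, $\Hom_H(\pi(\kappa),\chi)=\Hom_K(\kappa,\Ind_H^G\chi)$. We first restrict to $J$, where the twists \eqref{E:twist} are invisible. Mackey's formula gives
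$$
\cM:=\Hom_J(\kappa_J,\Ind_H^G\chi)=\prod_{c\in J\backslash X}\cM_c,\qquad
\cM_c\cong\Hom_{J\cap H_x}(\kappa_J,\chi_x)\quad(x\in c).
$$
Define $\Sigma=\mu^{-1}(\xi+\fg^0_0)$ and $\Sigma_c=\{(x,\zeta)\in\Sigma\mid x\in c\}$. The nonempty sets $\Sigma_c$ are compact and open in $\Sigma$; we call them \emph{cells}. Let $\sI_x$ be the image of $\fj\cap\fh_x$ in $\sV$.

\begin{lemma}\label{L:cells}
We have $\cM_c\neq0$ if and only if $\Sigma_c\neq\emptyset$. In that case $\sI_x$ is isotropic for $x\in c$, and $\dim\cM_c=|\sN_x|^{1/2}$, where $\sN_x=\sI_x^\perp/\sI_x$.
\end{lemma}

\begin{proof}
For $Y\in\fj$ the map $t\mapsto\exp(tY)$ is given by a power series on $\mathcal O$. So it takes all its values in $H_x$ as soon as it does so for infinitely many $t$. Therefore $J\cap H_x=\exp(\fj\cap\fh_x)$.

For $\cM_c$ to be nonzero, $\psi$ and $\chi_x$ must agree on $J_+\cap H_x$. Suppose they do. Then $\psi$ is trivial on commutators of $J\cap H_x$, so $\sI_x$ is isotropic. Also $\psi$ and $\chi_x$ combine to a character of the preimage of $\sI_x$ in $J$. Any such character occurs $|\sN_x|^{1/2}$ times in the Heisenberg representation.

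The agreement of $\psi$ and $\chi_x$ says that $M_x-\xi$ lies in $(\fj_+\cap\fh_x)^\perp=\fj_+^\perp+\fh_x^\perp$. This holds exactly when $M_x$ meets $\xi+\fj_+^\perp$. By Lemma~\ref{L:slice}, that is equivalent to $\Sigma_c\neq\emptyset$.
\end{proof}

\begin{cor}\label{C:exist}
Some $\pi(\kappa)$ is distinguished by $(H,\chi)$ if and only if $\Sigma\neq\emptyset$. If $\Sigma\neq\emptyset$, the group $\HH$ is unipotent and $p\nmid[K:J]$, then every $\pi(\kappa)$ is distinguished.
\end{cor}

\begin{proof}
The representations $\kappa$ are the constituents of $\Ind_J^K\kappa_J$, which gives the first statement. In the second, $K\cap H_x$ is a pro-$p$ group, so it lies in $J$. The restriction of $\kappa$ to $J$ is a multiple of $\kappa_J$. Thus $\Hom_{K\cap H_x}(\kappa,\chi_x)\neq0$ whenever $\cM_{Jx}\neq0$.
\end{proof}

\section{Fixed points and the multiplicity formula}\label{S:fixed}

From here until Section~\ref{S:counter}, $\GG^0=\TT$. At a point $m=(x,\zeta)$ of $\Sigma$, the operator $\ad\zeta$ is invertible on $\fg^1$. So $\mu$ is transverse to $\ft$, and we have a symplectically orthogonal decomposition
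\begin{equation}\label{E:tangent}
T_mM=T_m\Sigma\oplus\fg^1\cdot m,
\end{equation}
with form $\pm\langle\zeta,[Y,Y']\rangle$ on the second summand. Hence $\Sigma$ is symplectic, and so is the fixed point set $\Sigma^s$ of each $s\in T'$. For $(x,\zeta)\in\Sigma$ and $s\in T\cap H_x$, put
$$
\ep_x(s)=\sgn\det(s\,|\,\sI_x).
$$
For $s\in T'\cap H_x$, let $\ep(s,x)$ be the product of $\ep_x(s)$ and the sign of $w(s,\sN_x)$.

\begin{lemma}\label{L:volume}
Let $s\in T'$ preserve the cell $\Sigma_c$. Then $c^s$ is a single $J^s$-orbit, and $\vol(\Sigma_c^s)=|\sN_x^s|^{1/2}$ for $x\in c^s$. In particular, $\vol(\Sigma_c)=\dim\cM_c$.
\end{lemma}

\begin{proof}
The order of $s$ is prime to $p$ and $J$ is pro-$p$. So the first statement is Glauberman's lemma on coprime actions. For the same reason, taking $s$-invariants is exact on $\mathcal O$-modules, and averaging shows that $M_x^s$ meets $\xi+\fj_+^\perp$.

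We compute in two ways the volume of
$$
\Omega=\{(x',\zeta)\in M^s\mid x'\in c^s,\ \zeta\in\xi+\fj_+^\perp\}.
$$
First project to $c^s$. The base has the volume of the image of $\fj^s$ in $\fg^s/\fh_x^s$. The fibre over $x$ is a coset of the annihilator of the image of $\fj_+^s$. Liouville measure is the product of dual measures on base and fibre, so
$$
\vol(\Omega)=[\,\fj^s+\fh_x^s:\fj_+^s+\fh_x^s\,]=|\sV^s|/|\sI_x^s|.
$$

Second, Lemma~\ref{L:slice} shows that $(Y,m)\mapsto\exp(Y)m$ is a bijection $\fv^s\times\Sigma_c^s\to\Omega$. The left-trivialized differential of $\exp$ at $Y$ differs from the identity by an operator of norm less than $1$, and $\ft$ acts tangentially to $\Sigma$. So the Jacobian of this bijection, relative to \eqref{E:tangent}, is a unit. For the form $\langle\zeta,[\,,]\rangle$, the dual lattice of $\fv^s$ is $\fv^s\cap\fj_+$, so $\fv^s$ has volume $|\sV^s|^{1/2}$. Therefore
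$$\vol(\Sigma_c^s)=|\sV^s|^{1/2}/|\sI_x^s|=|\sN_x^s|^{1/2}.\qedhere$$
\end{proof}

\begin{theorem}\label{T:fixed}
For any algebraic subgroup $\HH$ and any toral supercuspidal representation $\pi(T,\theta)$,
$$\sum_{\theta'}m(\pi(T,\theta\theta'))=\vol(\Sigma),$$
where $\theta'$ runs over the characters of $T/T_{0+}$. This number is finite if and only if $\Sigma$ is compact, and then
$$
m(\pi(T,\theta))=\frac1{|T'|}\sum_{s\in T'}\theta(s)^{-1}\int_{\Sigma^s}\chi_x(s)\,\ep(s,x).
$$
\end{theorem}

\begin{proof}
The extension $\kappa(\theta)$ defines an action of $T'$ on $\cM$, whose invariants are $\Hom_H(\pi(T,\theta),\chi)$. By \eqref{E:twist}, the other eigenspaces are the corresponding spaces for the twists of $\theta$. So the sum of the multiplicities is $\dim\cM$, which equals $\vol(\Sigma)$ by Lemma~\ref{L:volume}. Each cell is compact and has volume at least $1$, whence the criterion for finiteness.

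An element $s\in T'$ permutes the spaces $\cM_c$. If it preserves $c$ and $x\in c^s$, then it acts on $\Hom_{J\cap H_x}(\kappa_J,\chi_x)$ by $\lambda\mapsto\chi_x(s)\,\lambda\circ\kappa(\theta)(s)^{-1}$. The character $\chi_x$ defines an $s$-stable lift of $\sI_x$ to the Heisenberg group. As $s$ has order prime to $p$, this lift is conjugate to the standard one by an element of $\sV^s$. So (W1) and (W2) give
\begin{equation}\label{E:trace}
\mathrm{tr}(s\,|\,\cM_c)=\theta(s)^{-1}\chi_x(s)\,\ep(s,x)\,|\sN_x^s|^{1/2}.
\end{equation}
The factor $\chi_x(s)\ep(s,x)$ is constant on the $J^s$-orbit $c^s$, and the last factor is $\vol(\Sigma^s_c)$. Summing over $c$ and averaging over $s$ yields the formula.
\end{proof}

\section{Spherical subgroups}\label{S:spherical}

Suppose now that $\XX=\GG/\HH$ is spherical. We begin by working over $C$; the geometry is that of F.~Knop \cite{Kn1,Kn2}, with the twist $\eta$ added. Fix a Borel subgroup $\BB=\TT\UU$. It has finitely many orbits on $\XX$ \cite{Br,Vi}. Put
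$$r=\dim\XX-\dim\UU,\qquad\bS=\mu^{-1}(\ft_\reg).$$
By \eqref{E:tangent}, the variety $\bS$ is empty or smooth of pure dimension $2r$. It is defined over $F$, and $\Sigma$ is open in $\bS(F)$.

Let $Z$ be a $\BB$-orbit and $x\in Z$. Let $\TT_Z$ be the image of $\BB\cap\HH_x$ in $\BB/\UU=\TT$, and set
$$
\fa_Z=\{\zeta\in\ft\otimes C\mid\langle\zeta,\cdot\rangle=\eta_x\text{ on }\fb\cap\fh_x\}.
$$
Neither depends on $x$. The set $\fa_Z$ is empty or an affine space under $\Lie(\TT_Z)^\perp$. Let $\bS_Z$ be the part of $\bS$ lying over $Z$. We call $Z$ \emph{principal} if $\fa_Z$ has dimension $r$ and meets $\ft_\reg$. A \emph{wall} is a nonempty $\fa_Z$ of dimension less than $r$.

\begin{lemma}\label{L:geometry}
The variety $\bS_Z$ has image $\fa_Z\cap\ft_\reg$ under $\mu$. If nonempty, it is irreducible of dimension $r+\dim\fa_Z$. The connected components of $\bS$ are the closures of the $\bS_Z$ with $Z$ principal, and these closures are distinct. For principal $Z$ there is a bijective $\TT$-equivariant morphism
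$$(f,\mu)\colon\bS_Z\longrightarrow\TT/\TT_Z\times(\fa_Z\cap\ft_\reg).$$
\end{lemma}

\begin{proof}
For regular $\zeta$, the group $\UU$ acts simply transitively on $\zeta+\fu$. Hence
$$\UU\times\bS_Z\cong\{(x,\zeta')\mid x\in Z,\ \zeta'\in M_x\cap(\ft_\reg+\fu)\}.$$
Since $\fu=\fb^\perp$, the set $M_x\cap(\zeta+\fu)$ is nonempty exactly when $\zeta\in\fa_Z$. It is then an affine space under $(\fh_x+\fb)^\perp$, whose dimension is $\mathrm{codim}\,Z$. So $\UU\times\bS_Z$ is an affine bundle over $Z\times(\fa_Z\cap\ft_\reg)$, and the first two assertions follow. The third holds because the $\bS_Z$ form a finite partition of the smooth variety $\bS$ into locally closed pieces.

Let $Z$ be principal, and let $f$ be the projection to $\UU\backslash Z\cong\TT/\TT_Z$. The fibre of $(f,\mu)$ over $(\UU x,\zeta)$ is the set of orbits of $\UU\cap\HH_x$ on $M_x\cap(\zeta+\fu)$. This action is free, and
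$$\dim(\UU\cap\HH_x)=\dim\UU-(\dim Z-r)=\mathrm{codim}\,Z.$$
So every orbit is open, and there is only one.
\end{proof}

A \emph{branch} of $\Sigma$ is a nonempty intersection of $\Sigma$ with a component of $\bS$. Such a component has an $F$-point, so it is defined over $F$. Hence so are the closure $\fa_Z$ of its image and the kernel $\TT_Z$ of the action of $\TT$ on it. We put $\bA_Z=\TT/\TT_Z$ and $\Omega_Z=\fa_Z\cap(\xi+\ft_0)$.

At a point of $\bS_Z$, the $\TT$-orbit is Lagrangian, and $d\mu$ identifies its normal space with the dual of $\Lie(\bA_Z)$. Therefore, on $\Sigma\cap\bS_Z$,
\begin{equation}\label{E:DH}
\text{Liouville measure}=(\text{Haar measure on }\bA_Z(F))\times(\text{dual measure on }\Omega_Z).
\end{equation}

We also need a parametrization of a cell $\Sigma_c$. Fix $x\in c$. The set $D=M_x\cap(\xi+\fj_+^\perp)$ is a coset of a lattice in $\fh_x^\perp$, so it is the set of $F$-points of a closed polydisc. Let $\mathcal T$ be the Tate algebra of this polydisc over $C$. By Lemma~\ref{L:slice},
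\begin{equation}\label{E:sigma}
\sigma(\zeta)=\exp(-Y(\zeta))\cdot(x,\zeta)
\end{equation}
defines a morphism $\mathrm{Spec}\,\mathcal T\to\bS$, and $\mu\circ\sigma$ takes its values within distance $1$ of $\xi$. From $J=\exp(\fv)T_{0+}$ and the uniqueness of $Y(\zeta)$ we get $\Sigma_c=T_{0+}\,\sigma(D)$. As $\mathrm{Spec}\,\mathcal T$ is connected, each cell lies in a single branch.

\begin{proposition}\label{P:necessary}
If $\HH$ is spherical, then $\Sigma$ is compact. If moreover $\pi(T,\theta)$ is distinguished, then there are a principal $Z$ and a point $(x,\zeta)\in\Sigma\cap\bS_Z$ such that $\theta=\chi_x\ep_x$ on $\TT_Z(F)$.
\end{proposition}

\begin{proof}
The non-principal pieces have measure zero. In a principal piece, each fibre of $\mu$ lies in one orbit of the compact group $\bA_Z(F)$. So $\vol(\Sigma)$ is finite by \eqref{E:DH}, and $\Sigma$ is compact.

If $\pi(T,\theta)$ is distinguished, then some $\cM_c$ has a nonzero vector fixed by the stabilizer of $c$ in $T'$. Choose $(x,\zeta)\in\Sigma_c$ in a principal piece $\bS_Z$. Any $s\in T'\cap\TT_Z(F)$ fixes the branch pointwise, so $\Sigma_c^s=\Sigma_c$. By Lemma~\ref{L:volume}, $s$ acts trivially on $\sN_x$. Then \eqref{E:trace} shows that $s$ acts on $\cM_c$ by the scalar $\theta(s)^{-1}\chi_x(s)\ep_x(s)$, which must be $1$. On the pro-$p$ part of $\TT_Z(F)$, the character $\ep_x$ is trivial and $\theta=\psi=\chi_x$.
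\end{proof}

\begin{definition}\label{D:regular}
The character $\theta$ is \emph{$X$-regular} if the ball $\{\zeta\in\ft\otimes C\mid|\zeta-\xi|\leq1\}$ meets no wall. Whenever we use this term we also require that $p$ not divide the number of components of $\TT_Z$, for $Z$ principal.
\end{definition}

\begin{theorem}\label{T:count}
Let $\HH$ be spherical and $\theta$ be $X$-regular. For each principal $Z$ that gives a branch of $\Sigma$, choose any $\xi_Z\in\Omega_Z$. Then
$$
m(\pi(T,\theta))=\sum_Z\#\Big(T\big\backslash\big\{(x,\xi_Z)\in\Sigma\cap\bS_Z\ \big|\ \theta=\chi_x\ep_x\text{ on }T\cap H_x\big\}\Big).
$$
\end{theorem}

\begin{proof}
Over the complement of the walls, $\bS$ is the disjoint union of its principal pieces. By Lemma~\ref{L:geometry} these are open and closed there. For a cell $\Sigma_c$, regularity therefore implies that the morphism \eqref{E:sigma} factors through one $\bS_Z$. Write $\bA=\bA_Z$.

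We claim that two points of $\Sigma_c$ with the same image under $\mu$ are $T_{0+}$-conjugate. We may take them in $\sigma(D)$. They differ by a unique $a\in\bA(C)$, which is then $F$-rational. For each algebraic character $\gamma$ of $\bA$, the function $\gamma\circ f\circ\sigma$ is a unit of $\mathcal T$. A unit of a Tate algebra is a constant times $1+u$, where $u$ has norm less than $1$. Hence $|\gamma(a)-1|<1$ for all $\gamma$. By \eqref{E:tau}, this means $a\in\exp(\Lie(\bA)_{0+})$. Now $X_*(\TT)\otimes\mathbb Z_p\to X_*(\bA)\otimes\mathbb Z_p$ is onto, by the hypothesis on the components of $\TT_Z$. Tensoring with $\PP_E$ and taking Galois invariants, which is exact because $p\nmid N$, we see that $\ft_{0+}$ maps onto $\Lie(\bA)_{0+}$. The claim follows.

The set $\Omega_Z$ is a coset of the annihilator of the image of $\ft_{0+}$ in $\Lie(\bA)$. So \eqref{E:DH} and the claim give
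$$
1\leq\dim\cM_c=\vol(\Sigma_c)=\frac{\vol(\mu(\Sigma_c))}{\vol(\Omega_Z)}\leq1.
$$
Thus $\dim\cM_c=1$ and $\sN_x=0$. Also $\mu(\Sigma_c)$ is closed and of full measure in $\Omega_Z$, so it equals $\Omega_Z$.

Consequently the cells in a branch correspond bijectively, and $T$-equivariantly, to the $T_{0+}$-orbits in its fibre over $\xi_Z$. An element of $T'$ preserves the cell through $(x,\xi_Z)$ if and only if it lies in $(T\cap H_x)T_{0+}$, that is, in $T'\cap H_x$. By \eqref{E:trace}, this group acts on the line $\cM_c$ by $\theta^{-1}\chi_x\ep_x$. That character is always trivial on $T_{0+}\cap H_x$. Taking $T'$-invariants in $\cM$ gives the formula.
\end{proof}

\begin{remark}
Let $\XX$ be symmetric and $\chi=1$. Then $\fa_Z$ is the $(-1)$-eigenspace of an involution of $\ft$. If it contains a regular element, it is conjugate to a Cartan subspace and has dimension $r$. So every wall lies in a root hyperplane, and every toral $\theta$ is $X$-regular. Theorem~\ref{T:count} is then a form of the toral case of \cite{HM}. For Whittaker models $\fa_Z$ is empty unless $Z$ is open, so there are no walls, and we recover the criterion of \cite{DR} in terms of Kostant sections.
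\end{remark}

\section{Consequences for $L$-packets}\label{S:packets}

We use two features of T.~Kaletha's correspondence \cite[\S5]{Ka}. First, the parameter of $\pi(T,\theta)$ is the composite of a tame $L$-embedding ${}^LT\to{}^LG$ with the parameter of a depth-zero twist of $\theta$. Second, the members of its packet on an inner form of $G$ are indexed by the rational classes of admissible embeddings $j$ of $\TT$. The member indexed by $j$ is $\pi(jT,\theta_j)$, where $\theta_j$ is a depth-zero twist of $\theta\circ j^{-1}$.

Suppose that $\GG$ is split, with split maximal torus $\TT_s$, that $\XX$ is quasi-affine and spherical, and that $\chi=1$. Form $\bS$ using $\TT_s$. If it is nonempty, then $W$ permutes its components transitively, the open Borel orbit is principal, and the stabilizer of the corresponding component is the little Weyl group $W_X$ \cite{Kn1,Kn2}. Let $\bA_X$ be the quotient of $\TT_s$ attached to the open orbit. The dual group $G_X^\vee$ of \cite{SV}, when defined, has maximal torus $A_X^\vee$ and Weyl group $W_X$, and its map to $G^\vee$ extends $A_X^\vee\to T_s^\vee$.

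\begin{cor}
In this setting, let $\pi(T,\theta)$ be any distinguished toral supercuspidal representation. After conjugation, its parameter $\varphi$ takes values in the preimage of $W_X$ in the normalizer of $T_s^\vee$, and maps wild inertia into the image of $A_X^\vee$. In particular, if $\XX$ and $\GG$ have the same rank, then $\varphi$ takes values in the image of $G_X^\vee$.
\end{cor}

\begin{proof}
Take $Z$ as in Proposition~\ref{P:necessary}. Choose $g\in\GG(\bar F)$ that conjugates $\TT_s$ to $\TT$ and carries the component of the open orbit to the closure of $\bS_Z$. Both components are defined over $F$. So the cocycle $\gamma\mapsto g^{-1}\gamma(g)$ has image in $W_X$, which proves the first assertion.

The torus $\bA_Z$ is the corresponding form of $\bA_X$. As $\theta$ is trivial on $T_{0+}\cap\TT_Z(F)$, it agrees on $T_{0+}$ with a character pulled back from $\bA_Z(F)$. Parameters of depth-zero characters are trivial on wild inertia, so the second assertion follows. If the ranks agree, the image of $G_X^\vee$ contains $T_s^\vee$, and hence the whole preimage of $W_X$.
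\end{proof}

Now let $\GG$ be arbitrary again, and let $\chi=\Lambda\circ f$ for a homomorphism $f\colon\HH\to\mathbb G_a$, possibly trivial. Each $\beta\in H^1(F,\HH)$ gives a pure inner form $(G_\beta,H_\beta,\chi_\beta)$.

\begin{cor}
Suppose $\HH$ is spherical, with exactly one principal orbit $Z$, and that $\TT_Z=1$. Let $\theta$ be $X$-regular. Then there is exactly one pair $(\beta,\pi)$ such that $\pi$ lies in the packet of $\pi(T,\theta)$ on $G_\beta$ and is distinguished by $(H_\beta,\chi_\beta)$. Its multiplicity is one.
\end{cor}

\begin{proof}
Here $\fa_Z=\ft\otimes C$, so we may take $\xi_Z=\xi$. By Lemma~\ref{L:geometry}, the variety $\Ad(\GG)\xi\cap(\eta+\fh^\perp)$ is an $\HH$-torsor over $F$. Rational classes of embeddings $j$ correspond to rational orbits in the stable class of $\xi$. So by Theorem~\ref{T:count}, the multiplicities in the packet on $G_\beta$ add up to the number of $H_\beta$-orbits of $F$-points in the twist of this torsor by $\beta$. This number is $1$ if $\beta$ is the class of the torsor, and $0$ otherwise.
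\end{proof}

\section{The failure of the wavefront condition}\label{S:counter}

We recall a theorem of C.~M\oe glin and J.-L.~Waldspurger \cite[I.16, I.17]{MW}. Let $\pi$ be irreducible. Consider the rational nilpotent orbits in its local character expansion, and those for which it has a generalized Whittaker model. These two sets have the same maximal elements for the $p$-adic closure order. In particular, their unions have the same Zariski closure.

Let $n$ be an even nilpotent element, placed in degree $-2$ by the grading of an $\mathfrak{sl}_2$-triple. Its generalized Whittaker functionals are the elements of $\Hom_U(\pi,\chi_n)$, where $U=\exp\fg_{>0}$ and $\chi_n(\exp Y)=\Lambda\langle n,Y\rangle$. For this pair, the fibre of $M$ over the base point is $n+\fg_{\geq0}$.

\begin{theorem}\label{T:counter}
Let $F=\mathbb Q_p$ with $p\equiv3\pmod4$ and $p\geq19$, and let $E=F(\sqrt p)$. Let $G$ be the quasi-split group $\mathrm{SU}_8$ attached to $E/F$. There are a symmetric subgroup $H=\mathrm S(\mathrm U_5\times\mathrm U_3)$ and an irreducible supercuspidal representation $\pi$ of $G$ such that:
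\begin{enumerate}
\item $\Hom_H(\pi,1)\neq0$;
\item the geometric wavefront set of $\pi$ is the closure of the orbit $\mathbf O$ with Jordan type $(6,2)$;
\item $\mathbf O$ does not meet $\fh^\perp$ over $\bar F$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The datum.} Note that $-1$ is not a norm from $E$. Let $V_0$ be the hermitian plane with an orthonormal basis. It is anisotropic. As a quadratic form in four variables over $F$, it represents every element of $F^\times$. In particular it represents $-2$, and by density it does so with both coordinates nonzero. So $2$ is a sum of two non-norms, and there is $b_3\in F$ such that $1+b_3$ and $1-b_3$ are both non-norms. Choose nonzero $b_1,b_2\in\PP$ with $b_1\neq\pm b_2$. Then $1\pm b_1$ and $1\pm b_2$ are norms. The polynomial
$$P(z)=z(z^2-b_1^2)(z^2-b_2^2)(z^2-b_3^2)$$
has seven distinct roots $\lambda$, and by Lagrange interpolation
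\begin{equation}\label{E:Lagrange}
\sum_\lambda\frac{\lambda^i}{P'(\lambda)}=0\quad(0\leq i\leq5),\qquad\sum_\lambda\frac{\lambda^6}{P'(\lambda)}=1.
\end{equation}
For each root $\lambda\neq0$ let $V_\lambda=Ev_\lambda$ be a hermitian line, and choose $v_0\in V_0$, in such a way that
$$(v_\lambda,v_\lambda)=(1-\lambda)/P'(\lambda)\qquad\text{for all seven roots }\lambda.$$
Let $V$ be the orthogonal sum of the $V_\lambda$. Let $A$ be the self-adjoint operator that acts on $V_\lambda$ by $\lambda$.

Since $P'$ is even and $(1-\lambda)/(1+\lambda)$ is a norm, $V_\lambda$ is isometric to $V_{-\lambda}$. This has two consequences. First, the determinant of $V$ is a norm, so the eight-dimensional space $V$ is split and $G=\mathrm{SU}(V)$. Second, there is a unitary involution $\iota$ that is the identity on $V_0$ and exchanges $V_\lambda$ with $V_{-\lambda}$. Its eigenspaces have dimensions $5$ and $3$. Let $H$ be its centralizer in $G$. Then $\fh^\perp$ consists of the elements of $\fg$ that anticommute with $\iota$.

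Put $\xi=t\sqrt p\,A$, with $t\in F$ of large absolute value. Then $\xi\in\fh^\perp$. Its centralizer $G^0=\mathrm S(\mathrm U(V_0)\times\mathrm U_1^6)$ is compact and contains a diagonal torus split by $E$. The derived group of $G^0$ is the norm-one group of the quaternion division algebra. Thus the filtration of $\fg^0$ jumps only in $\frac12\mathbb Z$, and $[G^0:G^0_{0+}]$ is prime to $p$. So the hypotheses of Sections~\ref{S:notation} and~\ref{S:construction} hold with $N=2$. By Corollary~\ref{C:exist}, some supercuspidal representation $\pi=\pi(\kappa)$ satisfies (1).

\emph{There is no model of type $(8)$ or $(7,1)$.} We claim that no nonzero $u\in V$ satisfies
\begin{equation}\label{E:moments}
(u,A^iu)=0\qquad(0\leq i\leq5).
\end{equation}
Write $u=\sum u_\lambda$. Then \eqref{E:moments} is a Vandermonde system of rank six in the seven numbers $(u_\lambda,u_\lambda)$. By \eqref{E:Lagrange}, it forces $(u_\lambda,u_\lambda)=\beta/P'(\lambda)$ for some $\beta\in F$. If $\beta=0$ then $u=0$, since every $V_\lambda$ is anisotropic. If $\beta\neq0$, then $\beta/(1-\lambda)$ is a norm for every $\lambda\neq0$. This cannot hold for both $\lambda=b_1$ and $\lambda=b_3$, which proves the claim.

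The projective space of $V$ is compact, so the claim persists for all operators near $A$. For $|t|$ large, it therefore holds with any $\zeta\in\xi+\fg^0_0$ in place of $A$, and hence with any $G$-conjugate of such a $\zeta$.

Now let $n\in\fg$ have type $(8)$ or $(7,1)$. It is even, and $V$ contains a vector $u\neq0$ of weight at least $6$. For $\zeta\in n+\fg_{\geq0}$ and $i\leq5$, the vector $\zeta^iu$ involves only weights at least $-4$, so it is orthogonal to $u$. Thus $\Sigma$ is empty for $(U,\chi_n)$. By Corollary~\ref{C:exist}, $\pi$ has no model for $n$.

\emph{There is a model of type $(6,2)$.} Let $v=\sum_\lambda v_\lambda$. By \eqref{E:Lagrange}, $(v,A^iv)=0$ for $i\leq4$, and $(v,A^5v)=-1$. So the span $L$ of $v,Av,\dots,A^5v$ is nondegenerate and split. Since $V$ is split, $L^\perp$ is a hyperbolic plane.

Let $u=(1-A)^{-1}v$, and let $v_0'$ span the orthogonal complement of $v_0$ in $V_0$. By \eqref{E:Lagrange}, the vectors $u$ and $v_0'$ form an orthogonal basis of $L^\perp$. Choose $a\in E$ such that $y=u+av_0'$ is isotropic. Since $Av_0'=0$ and $Au=u-v$, we have $(y,Ay)=(u,u)\neq0$. Consider the isotropic flag
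$$Ev\ \subset\ Ev+EAv\ \subset\ Ev+EAv+EA^2v+Ey.$$
Complete it by orthogonal complements and choose a splitting compatible with the form. This grades $V$, with weights $5,3,1,-1,-3,-5$ of multiplicities $1,1,2,2,1,1$.

The operator $A$ maps the first term of the flag into the second, and the second into the third. As $A$ is self-adjoint, it follows that $\xi\in n+\fg_{\geq0}$ with $n$ of degree $-2$. For $k=5$ and $k=3$, the map $n^k$ from weight $k$ to weight $-k$ is bijective because $(v,A^5v)\neq0$. It is also bijective for $k=1$, because the form $(\cdot,A\,\cdot)$ has matrix $\mathrm{diag}(-1,(u,u))$ on the vectors $A^2v,y$. So $n$ has type $(6,2)$, and the grading is that of an $\mathfrak{sl}_2$-triple through $n$.

For $(U,\chi_n)$, the set $\Sigma$ contains the point $\xi$ over the base point. By the second part of Corollary~\ref{C:exist}, $\pi$ has a model for $n$. Every partition of $8$ other than $(8)$ and $(7,1)$ is dominated by $(6,2)$. So (2) follows from \cite{MW}.

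\emph{The orbit $\mathbf O$ misses $\fh^\perp$.} Over $\bar F$, a nilpotent matrix that anticommutes with $\iota$ has a Jordan basis consisting of eigenvectors of $\iota$. The signs alternate along each block. If all blocks had even length, the two eigenspaces of $\iota$ would have equal dimension. Their dimensions are $5$ and $3$, which proves (3).
\end{proof}

\begin{remark}
The construction depends on writing $2$ as a sum of two non-norms. This is impossible for $\mathbb C/\mathbb R$, in agreement with the theorem of \cite{GS}. One could weaken $(\ast)$ by asking only that some rational orbit in the character expansion, maximal for the $p$-adic topology but possibly of smaller dimension, meet $\fh^\perp$ over $\bar F$. Theorem~\ref{T:counter} does not decide that statement.
\end{remark}

\end{document}
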